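\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\head}[1]{\medbreak\noindent{\sc #1}}
\newcommand{\state}[2]{\medbreak\noindent{\bf #1} {\sl #2}\medbreak}

\begin{document}

\title{Critical Ising random currents and the Brownian loop-soup in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random current of the Ising model is a random walk loop-soup conditioned on its occupation field. We prove that for the critical nearest-neighbour model on $\Z^d$, in every dimension $d\ge5$, this conditioning disappears in the scaling limit: the loops of the current converge to the Brownian loop-soup of intensity $1/2$. The clusters of the double current, together with their counting measures, converge to the loop-soup of intensity $1$ with its occupation measures. In dimension four we prove the convergence of these measures along a set of scales of logarithmic density one. The proofs use no lace expansion and no small parameter.
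\end{abstract}

\maketitle

\section{The scaling limit of critical random currents}

We start with the objects that appear in the two theorems. The dimension $d$ is at least $4$. Distances refer to the sup norm $|\cdot|$, the box of centre $x$ and radius $r$ is $\Lambda(x,r)$, and $\Lambda(r)=\Lambda(0,r)$. The constants $c,C>0$ may change from line to line.

\head{Ising correlations.}
On a finite graph with couplings $J_e\ge0$, we write $\langle\cdot\rangle_J$ for the Ising expectation, with weights $\exp(\sum_{xy}J_{xy}\sigma_x\sigma_y)$, and we put $\sigma_A=\prod_{x\in A}\sigma_x$. On $\Z^d$ we take nearest-neighbour couplings equal to $\beta\le\beta_c$, and the limit of boxes with free boundary conditions. We set $G_\beta(x)=\langle\sigma_0\sigma_x\rangle_\beta$, $G=G_{\beta_c}$ and $G(x,y)=G(y-x)$.

\head{Currents and their clusters.}
A current $n$ is a multigraph with $n_e\ge0$ parallel \emph{links} on each edge $e$. Its sources $\partial n$ are the sites of odd degree, and its weight is $w_J(n)=\prod_eJ_e^{n_e}/n_e!$. If $Z(J)$ is the total weight of sourceless currents, the total weight of those with sources $A$ is $Z(J)\langle\sigma_A\rangle_J$. The random current is the sourceless current with law $w_J/Z(J)$. The critical current on $\Z^d$ is its local limit for $J\equiv\beta_c$, and the critical double current $m=n_1+n_2$ is the sum of two independent copies. All clusters of $m$ are almost surely finite \cite{ADS}.

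\head{The loops of a current.}
At each site, pair the ends of the links uniformly at random, independently for different sites. This cuts the current into closed lattice paths, which we call its loops. Each pair is called a \emph{visit}. On a finite graph, these are the loops of a random walk loop-soup of intensity $1/2$ conditioned on the total time that it spends at each site, see \cite{W,LW}.

\head{The Brownian loop-soup.}
Consider Brownian motion with generator $\Delta$ in $\R^d$, its Green's function $g$ and its unnormalized bridge measures $P^t_{z,z}$. The loop-soup of intensity $\alpha$ is the Poisson process of intensity $\alpha\mu$, where $\mu=\int dz\int_0^\infty t^{-1}P^t_{z,z}\,dt$, see \cite{LaW,LJ}. Since $d\ge4$, its loops are simple closed curves. The occupation measure $\nu_\Gamma$ of a loop $\Gamma$ satisfies, for $k\ge2$ and $F\ge0$,
\begin{equation}\label{cyc}
\int\nu_\Gamma^{\otimes k}(F)\,\mu(d\Gamma)=\int F(z)\,\Cyc_g(z)\,dz,\qquad
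\Cyc_g(z_1,\dots,z_k):=\sum_\tau\prod_{i=1}^kg(z_i-z_{\tau(i)}),
\end{equation}
where $\tau$ runs over the $(k-1)!$ cyclic permutations. A set is called $(K,\eps)$-large if it meets $\Lambda(K)$ and has diameter at least $\eps$. For a lattice object, this refers to its image under scaling by $1/L$. A loop-soup has finitely many $(K,\eps)$-large loops.

\head{Convergence.}
We view loops as unrooted unoriented curves modulo reparametrization, with the uniform distance. Random collections of loops are said to converge if $\sum_\Gamma F(\Gamma)$ converges in law whenever $F\ge0$ is bounded, continuous and, for some $K$ and $\eps$, supported on $(K,\eps)$-large loops.

Let $\cT$ be the set of non-negative continuous functions with compact support in $\{(z,z')\in(\R^d)^2:z\ne z'\}$. For $f\in\cT$ and a Radon measure $\nu$ on $\R^d$, put $\nu[f]=\iint f\,d\nu\,d\nu$. A countable collection of such measures is described by the measures $\Xi^f=\sum_\nu\nu[f]\,\delta_\nu$, which live on the space of Radon measures with the vague topology. The weights $\nu[f]$ discard microscopic objects. Random collections of measures are said to converge if the finite measures $\Xi^f$ converge in law for the weak topology, jointly for any countable set of functions $f$.

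\state{Theorem 1 (loops).}{Let $d\ge5$. As $L\to\infty$, the loops of the critical random current on $\Z^d$, scaled by $1/L$, converge to the Brownian loop-soup of intensity $1/2$. Moreover, for all $K,\eps,\delta>0$, with probability tending to one, each $(K,\eps)$-large cluster of the current lies within distance $\delta L$ of one single loop.}

\state{Theorem 2 (clusters).}{Let $d\ge4$. There exist numbers $a_L>0$ and a set of scales $\cS\subset[1,\infty)$ such that, as $L\to\infty$ in $\cS$, the measures
$$\nu_\cC=\frac1{a_LL^2}\sum_{x\in\cC}\delta_{x/L},\qquad \cC\hbox{ a cluster of the critical double current},$$
converge to the occupation measures of the loops of a Brownian loop-soup of intensity $1$. If $d=4$, the set $\{\log L:L\in\cS\}$ has density one in $\R_+$. If $d\ge5$, then $\cS=[1,\infty)$, $a_L$ has a positive limit, and the large clusters converge at the same time to the corresponding loops in the Hausdorff distance.}

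\head{The results that we use.}
Write $s(B)=\langle\sigma_B\rangle$. For a set $B$ of even size, let $H(B)$ be the sum, over all pairings of $B$, of the products of two-point functions. On $\Z^d$, both refer to $\beta_c$.

\begin{itemize}
\item \emph{Correlation inequalities.} The numbers $s(B)$ are non-negative and increasing in the couplings (Griffiths). One has $s(B)\le H(B)$, also when points are repeated \cite{Ne}. The function $G(x)$ is non-increasing in each $|x_i|$, and $G(x+e_i-e_j)\le G(x)$ if $x_i\ge x_j$ \cite{MMS}.

\item \emph{The switching lemma} \cite{Ai}. On a finite graph, let $W^{A,A'}$ be the measure $w_J(n_1)w_J(n_2)/Z(J)^2$ on pairs of currents with sources $A$ and $A'$, so that $P=W^{\emptyset,\emptyset}$ is the law of the double current. Connections $\con$ refer to $m=n_1+n_2$. Let $\cF_B$ be the event that each cluster contains an even number of points of $B$. Then
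$$W^{A,A'}(\mathcal E\cap\cF_B)=W^{A\triangle B,A'\triangle B}(\mathcal E\cap\cF_B)$$
for every event $\mathcal E$ determined by $m$. In particular $P(\cF_B)=s(B)^2$. Under $P$, given $m$, the current $n_1$ is a uniformly chosen even sub-multigraph of $m$.

\item \emph{The infrared bound} \cite{FSS,ABF}. For $\beta\in[\beta_c/3,\beta_c)$, the function $G_\beta$ is summable and $0\le\hat G_\beta(p)\le C|p|^{-2}$ on $[-\pi,\pi]^d$. Also $G(x)\le C|x|^{2-d}$.

\item \emph{Lower bounds} \cite{DP}. For $|x|\ge2$, one has $G(x)\ge c|x|^{2-d}$ if $d\ge5$, and $G(x)\ge c|x|^{-2}/\log|x|$ if $d=4$. For $d\ge5$ and $\beta\in[\beta_c/3,\beta_c)$, there is a set $S\ni0$ such that
\begin{equation}\label{sharp}
S\subset\Lambda\big(C(\beta_c-\beta)^{-1/2}\big),\qquad
\beta\sum_{x\in S,\ y\notin S,\ x\sim y}\langle\sigma_0\sigma_x\rangle_{S,\beta}\le\frac12,
\end{equation}
where $\langle\cdot\rangle_{S,\beta}$ is the free measure in $S$. Indeed, \cite{DP} gives $G_\beta(x)\ge c|x|^{2-d}$ up to a constant times the smallest diameter of a set with the second property, while $\sum_xG_\beta(x)\le C/(\beta_c-\beta)$ by \cite{Ai}.

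\item \emph{Triviality} (\cite{Ai,Fr} for $d\ge5$, \cite{ADC} for $d=4$). Let $\phi\ge0$ be continuous, non-zero and compactly supported. The moments of $\sum_x\phi(x/L)\sigma_x$, normalized to have variance one, converge to the Gaussian moments. Since $H-s\ge0$, this gives for fixed $K$ and $j$
\begin{equation}\label{triv}
\sum_{D\subset\Lambda(KL),\ |D|=2j}\big(H(D)-s(D)\big)=o(V_L^j),\qquad V_L:=\sum_{x,y\in\Lambda(2KL)}G(x,y).
\end{equation}
\end{itemize}

Sections 2 and 3 prove the convergence of the measures. Sections 4 and 5 pass from measures to sets and curves when $d\ge5$. Earlier work is discussed in Section 6.

\section{The two-point function}

\state{The two-point lemma.}{There exist $a_L$ and $\cS$, with the properties listed in Theorem 2, such that as $L\to\infty$ in $\cS$, the measure $(a_LL^2)^{-1}\sum_xG(x)\delta_{x/L}$ converges vaguely to $g(z)dz$, and $G(x_L)\sim a_LL^{2-d}g(z)$ whenever $x_L/L\to z\ne0$.}

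\noindent{\bf Proof.}
Let $\beta\in[\beta_c/3,\beta_c)$. Let $v$ be one of the vectors $e_i$ or $e_i+e_j$ ($i\ne j$), and let $k\in\R^d$ be orthogonal to $v$, with $|k|\le1$ in the second case. The sequence $b(n)=\sum_{x\cdot v=n}G_\beta(x)e^{ik\cdot x}$ is real and even. The reflection in $v^\perp$ preserves the lattice, and the spins on the two sides are independent given the spins on $v^\perp$. So any function of the spins in $\{x\cdot v\ge0\}$ has non-negative correlation with the conjugate of its mirror image. Applying this to $\sum_x\alpha_{x\cdot v}e^{ik\cdot x}\sigma_x$, truncated to a large box, shows that $(b(n+n'))_{n,n'\ge0}$ is positive semi-definite. As $b$ is summable, Hamburger's theorem gives $b(n)=\int\lambda^{|n|}\varrho(d\lambda)$ for a positive measure $\varrho$ on $(-1,1)$. Hence
$$\hat G_\beta(k+tv)=\int\frac{1-\lambda^2}{1-2\lambda\cos t+\lambda^2}\,\varrho(d\lambda).$$
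For $|t|\le\pi/2$, the values $\lambda\le0$ contribute at most $\hat G_\beta(k+\pi v/2)\le C$. Thus
\begin{equation}\label{st}
0\le\hat G_\beta(k+tv)-T(2-2\cos t)\le C,\qquad T(y)=\int_{(0,\infty)}\frac{\varsigma(dy')}{y+y'},
\end{equation}
for a positive measure $\varsigma$. The function $T$ is non-increasing and $yT(y)$ is non-decreasing. Furthermore $1/T$ is concave, since $2(T')^2\le TT''$ by the Cauchy--Schwarz inequality.

\head{The normalization.}
For $k=0$ and $v=e_1$, put $h_\beta(t)=yT(y)$ with $y=2-2\cos t$. These functions are non-decreasing, uniformly bounded, and equicontinuous on compact subsets of $(0,1]$. Fix a sequence $\beta\uparrow\beta_c$ along which they converge to some $h$, and set $a_L=h(1/L)$. By \eqref{st}, replacing a coordinate of $p\in[-\pi/2,\pi/2]^d$ by $0$ decreases $\hat G_\beta(p)$ by at most $C$. Doing so for all coordinates but the largest, and using the two monotonicity properties of $T$, we get
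\begin{equation}\label{dom}
\hat G_\beta(p/L)\le C+CL^2h_\beta(1/L)\,(1+|p|^{-2}),\qquad|p|\le\pi L.
\end{equation}
For $\phi$ smooth with compact support,
\begin{equation}\label{planch}
\sum_xG_\beta(x)\phi(x/L)=(2\pi)^{-d}\int_{\R^d}\hat G_\beta(p/L)\,\hat\phi(p)\,dp.
\end{equation}
The region $|p|>\pi L$ contributes $o(1)$ uniformly in $\beta$, because $\hat G_\beta$ has mean one over a period. Letting $\beta\uparrow\beta_c$, we find $\sum_{|x|\le L}G(x)\le C(1+a_LL^2)$. For large $L$, the lower bounds on $G$ therefore give $a_L\ge c$ if $d\ge5$, and $a_L\ge c/\log L$ if $d=4$.

Recall that $a_L$ is non-increasing. If $d\ge5$, it has a positive limit and we take $\cS=[1,\infty)$. If $d=4$, we take
$$\cS=\big\{L\ge3:\ a_{L/\log L}\le(1+(\log L)^{-1/2})\,a_{L\log L}\big\}.$$
For large $U$, the monotone function $u\mapsto\log a_{\exp u}$ varies by $O(\log U)$ on $[0,3U]$. Its variation over $[u-\log2U,u+\log2U]$, integrated over $u\in[U,2U]$, is thus $O(\log^2U)$. So the set of $u\in[U,2U]$ with $e^u\notin\cS$ has measure $O(U^{1/2}\log^2U)$. In all cases, $a_{tL}/a_L\to1$ along $\cS$ for each $t>0$.

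\head{The limit.}
Choose $\beta_L$ in our sequence, so close to $\beta_c$ that $h_{\beta_L}/h\to1$ uniformly on $[L^{-2},1]$ and $G_{\beta_L}/G\to1$ uniformly on $\Lambda(L^2)$. Let $\psi:\R^d\to[0,\infty]$ be any limit point, for pointwise convergence as $L\to\infty$ in $\cS$, of the functions $a_LL^2/\hat G_{\beta_L}(p/L)$. It has the lattice symmetries, and $\psi(te_1)=t^2$. By \eqref{st}, $\psi(k+tv)$ is a concave function of $t^2\in[0,\infty)$ whenever $k\perp v$. Being non-negative, this function is also non-decreasing.

In particular $\psi(p)\ge p_1^2$. Writing $p=(p_1,p')$, concavity gives for $t>|p_1|$
$$\psi(p)\ge(1-p_1^2/t^2)\,\psi(0,p')+(p_1^2/t^2)\,\psi(t,p').$$
Letting $t\to\infty$ yields $\psi(p)\ge\psi(0,p')+p_1^2$. Repeating this in the other coordinates, we see that $\chi(p):=\psi(p)-\sum_ip_i^2$ is non-negative. It is still concave in $t^2$ along the lines $k+tv$, and it vanishes on the axes.

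We show that $\chi(p)=0$ by induction on the number of non-zero coordinates of $p$. By symmetry, assume $p_1>0>p_2$. Then $p$ lies on the line $k+t(e_1+e_2)$ with $k=(q,-q,p_3,\dots,p_d)$ and $q=(p_1-p_2)/2>0$. The point $t=q$ of this line has fewer non-zero coordinates, so $\chi$ vanishes there. A non-negative concave function that vanishes at an interior point is identically zero, so $\chi(p)=0$.

The limit point $\psi$ is therefore always $\sum_ip_i^2$. The vague convergence follows from \eqref{dom}, \eqref{planch} and dominated convergence. If all coordinates of $z$ are positive, $G(x_L)$ lies between the averages of $G$ over two small macroscopic cubes with corner $x_L$, which gives the pointwise statement. If some coordinates of $z$ vanish, we reduce to this case by the inequalities of \cite{MMS}. For the lower bound we increase these coordinates slightly, and for the upper bound we transfer to them a small part of the largest coordinate.
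\qed

\section{From Wick's rule to occupation measures}

The first inequality below turns an approximate Wick rule for spins into an approximate independence of clusters. For disjoint sets $B_1,\dots,B_r$ of even size, let $\mathcal E(B_1,\dots,B_r)$ be the event that all the $\cF_{B_i}$ hold and that no cluster meets two different $B_i$.

\state{The ``Wick implies Poisson'' lemma.}{Let $r\ge2$ and $D=B_1\cup\dots\cup B_r$. Then
\begin{equation}\label{wp}
0\le P(\mathcal E(B_1,\dots,B_{r-1}))\,s(B_r)^2-P(\mathcal E(B_1,\dots,B_r))\le\frac{|D|}2\,H(D)\big(H(D)-s(D)\big).
\end{equation}
For every non-empty set $D$ of even size and every site $v$,
\begin{equation}\label{one}
P(\cF_D,\ v\con D)\le2H(D)\sum_{x,y\in D,\ x\ne y}G(x,v)\,G(v,y)\,H(D\setminus\{x,y\}).
\end{equation}}

\noindent{\bf Proof.}
We work on a finite connected graph, where $G$ stands for the two-point function. The inequalities pass to $\Z^d$ because all clusters are finite.

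Let $s_A(B)$ be the correlation $\langle\sigma_B\rangle$ in the random graph obtained by deleting all edges that touch the clusters of $A$. It lies in $[0,s(B)]$, and it vanishes if $A\con B$. Let $A$ and $B$ be disjoint, let $A_1,A_2\subset A$, and let $\mathcal E$ be an event determined by the clusters of $A$. Summing over the currents outside these clusters gives
\begin{equation}\label{cond}
\begin{aligned}
W^{A_1\cup B,\,A_2}(\mathcal E,\,A\ncon B)&=W^{A_1,A_2}[1_{\mathcal E}\,s_A(B)],\\
W^{A_1\cup B,\,A_2\cup B}(\mathcal E,\,A\ncon B)&=W^{A_1,A_2}[1_{\mathcal E}\,s_A(B)^2].
\end{aligned}
\end{equation}

Take $B=B_r$, $A=D\setminus B$ and $\mathcal E=\mathcal E(B_1,\dots,B_{r-1})\subset\cF_A$. By switching and \eqref{cond}, the middle term of \eqref{wp} equals $E[1_{\mathcal E}(s(B)^2-s_A(B)^2)]$, which is non-negative. To bound it from above, we use $x^2-y^2\le2x(x-y)$ twice, and \eqref{cond} first for the clusters of $A$ and then for those of $B$:
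\begin{align*}
E\big[1_{\cF_A}(s(B)^2-s_A(B)^2)\big]&\le2s(B)\,W^{A,A}[s(B)-s_A(B)]\\
&=2s(B)\big(s(A)^2s(B)-W^{D,A}(A\ncon B)\big)\\
&=2s(B)\,W^{B,\emptyset}[s(A)^2-s_B(A)^2]\\
&\le4s(A)s(B)\,W^{B,\emptyset}[s(A)-s_B(A)]\\
&=4s(A)s(B)\,W^{B,A}(A\con B).
\end{align*}
By switching, $W^{B,A}(A\con B)=W^{D,\emptyset}(\cF_A,\,A\con B)$. Under $W^{D,\emptyset}$, the number of connected unordered pairs in $D$ is always at least $|D|/2$. On the last event it is at least $|D|/2+4$, since some cluster contains at least four points of $D$. By switching again, the integral of this number is
$$\sum_{\{x,y\}\subset D}G(x,y)\,s(D\setminus\{x,y\})\le\frac{|D|}2H(D).$$
Hence $4W^{B,A}(A\con B)\le|D|(H(D)-s(D))/2$. As $s(A)s(B)\le H(D)$, this proves \eqref{wp}.

The bound \eqref{one} is clear if $v\in D$. Otherwise, its left-hand side is
$$E[s(D)^2-s_{\{v\}}(D)^2]\le2s(D)\,W^{D,\emptyset}(v\con D)\le2s(D)\sum_{x\in D}G(x,v)\,s(D\triangle\{x,v\}),$$
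and we conclude with $s\le H$.
\qed

\medbreak\noindent{\bf Proof of the convergence of the measures in Theorem 2.}
Let $L\to\infty$ in $\cS$, and put $u=a_LL^{2-d}$. A tuple or a set of sites is called $\kappa$-separated if its points lie in $\Lambda(L/\kappa)$ and are at mutual distance at least $\kappa L$. All two-point functions between such points are of order $u$.

\head{Connections between separated points.}
Let $\pi$ be a partition of $\{1,\dots,2k\}$ into blocks of even size. Let $p_\pi(x)$ be the probability that the clusters induce exactly $\pi$ on $x=(x_1,\dots,x_{2k})$, and write $x_b=(x_i)_{i\in b}$. We claim that
\begin{equation}\label{part}
\sum_{x\ \kappa\text{-separated}}\Big|p_\pi(x)-\prod_{b\in\pi}\Cyc_G(x_b)\Big|=o\big((L^du)^{2k}\big).
\end{equation}
Iterate \eqref{wp}, starting from $P(\mathcal E(B_1))=s(B_1)^2$, and then replace $s$ by $H$. This shows that the sum of $p_{\pi'}(x)$ over the even refinements $\pi'$ of $\pi$ differs from $\prod_{b\in\pi}H(x_b)^2$ by at most
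$$C\sum_{D\subset\{x_1,\dots,x_{2k}\},\ |D|\text{ even}}u^{2k-|D|/2}\,\big(H(D)-s(D)\big).$$
Since $V_L\le CL^{2d}u$, the sum of this error over $x$ is $o((L^du)^{2k})$ by \eqref{triv}. On the other hand, the superposition of two pairings is a union of even cycles, and each cycle of length at least four arises in two ways. So $\prod_{b\in\pi}H(x_b)^2$ is the sum of $\prod_{b\in\pi'}\Cyc_G(x_b)$ over the same $\pi'$. Induction over partitions, starting with the finest ones, gives \eqref{part}.

\head{Conditional bounds.}
Fix a symmetric $f\in\cT$, and take $\kappa$ so small that pairs with $f(x/L,y/L)>0$ are $\kappa$-separated. Put
$$M(dz)=\sum_\cC\Big(\int f(z,z')\,\nu_\cC(dz')\Big)\nu_\cC(dz),\qquad X=M(\R^d)=\sum_\cC\nu_\cC[f].$$
As $P(x\con y)=G(x,y)^2$, the mean of $X$ is bounded. Let $D$ be a $\kappa$-separated even set of bounded size, so that $P(\cF_D)$ is of order $u^{|D|}$. Let $\nu_D$ be the sum of the measures of the clusters of $D$, and let $M_D$ be the contribution of all other clusters to $M$. For a box $Q$ of radius $t\le1/\kappa$, uniformly in $D$ and in the centre of $Q$,
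\begin{equation}\label{palm}
E[\nu_D(Q)\mid\cF_D]\le Ct^2+o(1),\qquad E[M_D(Q)\mid\cF_D]\le Ct^d+o(1).
\end{equation}
The first bound follows from \eqref{one} and the two-point lemma, since one of $G(x,v)$ and $G(v,y)$ is $O(u)$. The second holds because, given the clusters of $D$, two sites $x,y$ outside them are connected with probability at most $G(x,y)^2$. Since
$$M(Q)\le\|f\|_\infty\,\nu_D(Q)\,\nu_D(\Lambda(1/\kappa))+M_D(Q),$$
the variable $X$ is tight under $P(\,\cdot\mid\cF_D)$, uniformly in $D$ and $L$.

The same bounds for $D=\{x,y\}$ show that, given $x\con y$, the mass $M(\Lambda(x/L,t))$ tends to zero in probability as $L\to\infty$ and then $t\to0$. Summing over $x$ and $y$, we see that $M(\{z:M(\Lambda(z,t))>\eps\})$ has mean tending to zero, for each $\eps>0$. Since $X$ is tight, it follows that
\begin{equation}\label{diag}
\int M(\Lambda(z,t))\,M(dz)\to0\quad\text{in probability, as $L\to\infty$ and then $t\to0$.}
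\end{equation}

\head{The moments of a limit.}
For $f_1,\dots,f_j\in\cT$ bounded by $f$, set
$$\Phi(f_1,\dots,f_j)=\sum_\cC\prod_{i\le j}\nu_\cC[f_i]\le X^j.$$
These variables are tight. Let $Y$ be a product of several of them, involving $k$ functions in all. Then $Y$ is $(L^du)^{-2k}$ times a sum over $2k$-tuples of sites, each weighted by the test functions and by a sum of indicators of even partitions. Let $Y_\kappa$ be the contribution of the $\kappa$-separated tuples.
\begin{itemize}
\item By \eqref{part}, the two-point lemma and \eqref{cyc}, $E[Y_\kappa]$ converges to the corresponding expectation for the loop-soup of intensity $1$. For a Poisson process, different loops contribute exactly the product over blocks that appears in \eqref{part}.
\item For fixed $\kappa$, the variables $Y_\kappa$ are uniformly integrable. Indeed $Y_\kappa\le X^k$, and $E[Y_\kappa1_{X>A}]\le C\max_DP(X>A\mid\cF_D)$, which is uniformly small for large $A$.
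\item For small $\kappa$, we have $0\le Y-Y_\kappa\le4k^2X^{k-2}\int M(\Lambda(z,\kappa))M(dz)$ if $k\ge2$, and $Y=Y_\kappa$ if $k=1$. This is controlled by \eqref{diag}.
\end{itemize}
In any joint subsequential limit in law, $Y$ is therefore the increasing limit of the $Y_\kappa$, and it has the same mean as for the loop-soup. In other words, all joint moments of the limiting variables $\Phi$ are those of the loop-soup.

\head{The moments determine the limit.}
For the loop-soup, $E[X^j]$ is a sum of at most $(2j)!$ integrals of products of $g$ along cycles. Each cycle contains two points at distance at least $c$. So a cycle of length $l$ has one factor bounded by $Cl^{d-2}$, and its other factors form a chain whose integral is at most $C^l$. Hence $E[X^j]\le C^j(2j)!$.

By Carleman's criterion on the half-line, for each monomial $Y$, the numbers $E[YX^j]$ determine the measure $E[Y1_{X\in\,\cdot\,}]$. They thus determine all joint moments of the $\Phi$ on the event $\{X\le A\}$, where these variables are bounded. So the variables $\Phi$ converge jointly in law to those of the loop-soup. Note that any finite subset of $\cT$ is bounded by some symmetric $f\in\cT$.

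Finally, \eqref{palm} bounds $E\sum_\cC\nu_\cC[f]\,\nu_\cC(\Lambda(K))$ for each $K$. The mean measures of the $\Xi^f$ are therefore bounded and tight, so that the $\Xi^f$ are tight. Take a countable measure-determining family $(f_i)$ in $\cT$. The variables $\Phi(f,f_{i_1},\dots,f_{i_j})$ are the moments of the image of $\Xi^f$ under the continuous map $\nu\mapsto(\nu[f_i])_i$. The $i$-th coordinate is at most $\Phi(f_i)$ on the support of this image. In any subsequential limit, the images therefore have the same joint law as for the loop-soup. Now, if $\nu$ is non-zero and has no atoms, no other measure $\nu'$ satisfies $\nu'\otimes\nu'=\nu\otimes\nu$ off the diagonal. This identifies the limit of the $\Xi^f$.
\qed

\section{Tracing the loops}

From now on $d\ge5$. Convergence of measures says nothing about long pieces of clusters that carry little mass, or about how the pieces are joined. The next lemma deals with both questions. The clusters are those of $m=n_1+n_2$, and the loops are those of $n_1$ together with those of $n_2$.

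\state{The regularity lemma.}{For all $K,\eps,\eta>0$, there is $\delta>0$ such that for all large $L$, the following hold with probability at least $1-\eta$.
\begin{itemize}
\item[(a)] If the cluster of a site $x\in\Lambda(KL)$ leaves $\Lambda(x,\eps L)$, it has at least $\delta L^2$ sites in this box.
\item[(b)] Any two sites of $\Lambda(KL)$ that are connected and at distance at most $\delta L$ are connected by a path of diameter at most $\eps L$.
\item[(c)] Take any two visits in $\Lambda(KL)$ at distance at most $\delta L$. If they belong to the same loop, one of the two arcs between them has diameter at most $\eps L$. If they belong to different loops, one of these loops has diameter at most $\eps L$.
\end{itemize}}

We first derive four estimates, \eqref{four}, \eqref{fastloop}, \eqref{thin} and \eqref{far}. They are proved in finite boxes, and they pass to $\Z^d$ by local convergence. Below, $J$ denotes finitely supported couplings with values in $[0,\beta_c]$.

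\head{Tracing a current.}
To trace a current from a site $x_0$, choose uniformly one of the links at the present site, cross it, erase it, and repeat. Let $\gamma=(x_0,\dots,x_k)$ be a lattice path and $q=(q_0,\dots,q_{k-1})\in[0,1]^k$. Put $J^0=J$, and obtain $J^{i+1}$ from $J^i$ by multiplying all couplings at $x_i$ by $q_i$. Define
$$\rho_J(\gamma,dq)=\frac{Z(J^k)}{Z(J)}\prod_{i<k}J^i_{x_ix_{i+1}}\,dq_i,\qquad\rho_J(\gamma)=\int\rho_J(\gamma,dq).$$
If $n$ is obtained from $n'$ by adding one link on $e=x_0x_1$, then
$$w_J(n)\,\frac{n_e}{\deg_n(x_0)}=\frac{J_e\,w_J(n')}{\deg_{n'}(x_0)+1}=J_e\int_0^1w_{J^1}(n')\,dq_0.$$
Iterating, we get for every current $n'$
\begin{equation}\label{trace}
\sum_n\frac{w_J(n)}{Z(J)}\,P_n(\text{the first $k$ steps follow $\gamma$ and leave $n'$})=\int\rho_J(\gamma,dq)\,\frac{w_{J^k}(n')}{Z(J^k)}.
\end{equation}
The measures $\rho$ are multiplicative under concatenation, the second path using the smaller couplings left by the first. We need two further properties.
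\begin{itemize}
\item If $\partial n=\{x\}\triangle\{y\}$, the tracing from $x$ must reach $y$. Sum \eqref{trace} over sourceless $n'$. This shows that the paths from $x$ stopped at their first passage at $y$ have total weight $\langle\sigma_x\sigma_y\rangle_J$. The number of passages at $y$ is at most $1+\deg_n(y)$, which has bounded mean given the parities of all the $n_e$. So the total weight of \emph{all} paths from $x$ to $y$ is at most $CG(x,y)$.
\item The ratio $\rho_J(\gamma)/\prod_iJ_{x_ix_{i+1}}$ is non-increasing in $J$. Indeed $J^k_e=b_eJ_e$, where $b_e\in[0,1]$ depends only on $\gamma$ and $q$. The derivative of $\log(Z(J^k)/Z(J))$ in $J_e$ is then $b_e\langle\sigma_e\rangle_{J^k}-\langle\sigma_e\rangle_J\le0$.
\end{itemize}

\head{Following a loop.}
In the random current, mark a link from a site $z$ to a neighbour $x_0$ and erase it. Summing over the possible marked links produces a factor $J_{zx_0}\le\beta_c$. Following the loop of this link from $x_0$, and revealing the pairings as we go, is the same as tracing, except that the loop may close whenever it is at $z$. By \eqref{trace}, the mean number of such links whose loop continues along $\gamma$ before closing is at most $\beta_c\,\rho_J(\gamma)\,G(x_k,z)$. When the loop closes, the right-hand side of \eqref{trace} also bounds the weight of what remains by that of a uniformly paired sourceless current with smaller couplings.

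Consequently, suppose that $z_2$ and $z_4$ are both at distance at least $R/2\ge2$ from $z_1$ and from $z_3$. Let $N$ be the number of quadruples of visits to $z_1,\dots,z_4$ which either lie on one loop in this cyclic order, or lie on two different loops, one containing the first two visits and one the last two. Summing over the successive paths between these sites gives four two-point functions at distance of order at least $R$, so that
\begin{equation}\label{four}
E[N]\le CR^{4(2-d)}.
\end{equation}

\head{Fast paths.}
Let $t\ge1$ and $\beta=\beta_ce^{-1/t}$, and take $S$ as in \eqref{sharp}. It has diameter $O(\sqrt t)$. Suppose that $J\le\beta$, and consider the paths from $0$ stopped on leaving $S$ through a given edge $xy$. Their weights increase if we delete all couplings except those inside $S$ and the one on $xy$. Their total weight is then $\tanh(J_{xy})\langle\sigma_0\sigma_x\rangle_{S,J}$. By \eqref{sharp}, the paths stopped on leaving $S$ thus have total weight at most $1/2$. If we recentre $S$ at the present position after each exit, the paths stopped at their $j$-th exit have total weight at most $2^{-j}$.

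Let $r\ge C\sqrt t$ with $C$ large. Stop a path from $x$ at the first of these exits that occurs at distance at least $r/2$ from $x$, and let $\mathcal A$ be the set of stopped paths with at most $t$ steps. They stay in $\Lambda(x,3r/4)$ and make at least $cr/\sqrt t$ exits. Every path from $x$ that reaches distance $r$ within $t$ steps begins with an element of $\mathcal A$. By the monotonicity in $J$, for all $J\le\beta_c$,
\begin{equation}\label{fast}
\sum_{\gamma\in\mathcal A}\rho_J(\gamma)\le e\sum_{\gamma\in\mathcal A}\rho_{e^{-1/t}J}(\gamma)\le Ce^{-cr/\sqrt t}.
\end{equation}
Let $N(x,r,t)$ be the number of visits to $x$ from which the loop, followed in one of the two directions, reaches distance $r$ within $t$ steps. Applying \eqref{fast} after the first link gives
\begin{equation}\label{fastloop}
E[N(x,r,t)]\le Cr^{2-d}e^{-cr/\sqrt t}\qquad\text{for }r\ge C\sqrt t.
\end{equation}

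\head{Thin clusters.}
Let $\cC_r(x)$ be the set of sites connected to $x$ inside $\Lambda(x,r)$. We claim that for integers $r\ge1$, for $|x-y|\ge2r$ and $t>0$,
\begin{equation}\label{thin}
P\big(x\con y,\ |\cC_r(x)|\le t\big)\le Cr^{2(2-d)}e^{-cr/\sqrt t}.
\end{equation}
We may assume $r\le t\le cr^2$. By switching, we give both currents the sources $x$ and $y$. The second one contributes a factor at most $G(x,y)$. The tracing of the first one from $x$ reaches distance $r$ after seeing at most $t$ different sites. Let $k=\lceil At\rceil$ for a large constant $A$. Either the tracing reaches distance $r$ within $k$ steps, and \eqref{fast} applies to its initial segment, or its first $k$ steps stay in $\Lambda(x,r)$ and see at most $t$ sites.

In the second case, let $j_v$ be the number of departures from the site $v$. Integrating over $q$ gives
$$\rho_J(\gamma)\le\beta_c^k\prod_v\frac1{j_v!}\le\frac{(\beta_ct)^k}{k!}\le(e\beta_c/A)^k.$$
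There are at most $(2d)^k$ such paths, so their total weight is at most $2^{-k}$ if $A$ is large. In both cases the initial segment ends at distance at least $r$ from $y$, so the sum over $n'$ in \eqref{trace} contributes at most $Cr^{2-d}$. This proves \eqref{thin}.

\head{Long detours.}
For an integer $R$ and $|x-y|\le R/2$, we have
\begin{equation}\label{far}
P\big(x\con y\text{, but not inside }\Lambda(x,R)\big)\le CR^{2(2-d)}.
\end{equation}
After switching, each of the two currents has sources $x,y$ and must connect $y$ to a face of $\Lambda(x,R)$. It suffices to bound the normalized weight of this event, for one current and one face, by $G(x,\bar y)\le CR^{2-d}$, where $\bar y$ is the mirror image of $y$ in that face. The normalized weight of a local event is the expectation of a local function of the spins, so its limit can be computed along boxes that are symmetric in the hyperplane of the face.

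Fold the current along this hyperplane. Given the folded multigraph, all the ways of assigning a side to its links outside the hyperplane have the same weight. Choose, as a function of the folded multigraph, a simple path from $y$ stopped on the hyperplane, and change the side of each of its links. This is a weight-preserving injection into the configurations with sources $x,\bar y$, which gives the bound.

\medbreak\noindent{\bf Proof of the regularity lemma.}
We may assume $\eps\le1$. For a small $\theta_0>0$, put $\theta(r)=\theta_0r^2(r/L)^{1/4}$. We first show that, with probability tending to one as $\theta_0\to0$, uniformly in $L$, the following hold for all powers of two $r\in[1,L]$ and all $x\in\Lambda((K+3)L-2r)$:
\begin{itemize}
\item[(i)] if the cluster of $x$ reaches distance $r$ from $x$, then $|\cC_r(x)|>\theta(r)$;
\item[(ii)] $N(x,r,\theta(r))=0$.
\end{itemize}
Both are trivial when $\theta(r)<1$.

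Suppose that $r$ is the smallest scale at which (i) fails, at a site $x$. Let $y$ be a site of its cluster at distance $r$ from $x$. By minimality, $\cC_{r/8}(x)$ and $\cC_{r/8}(y)$ both have more than $\theta(r/8)$ sites. Each pair $(x',y')$ taken from these two sets satisfies $x'\con y'$, $r/2\le|x'-y'|\le2r$ and $|\cC_{r/4}(x')|\le\theta(r)$. By \eqref{thin} and Markov's inequality, the probability of finding so many pairs is at most
$$\frac{CL^dr^{4-d}e^{-cr/\sqrt{\theta(r)}}}{\theta(r/8)^2}\le C\theta_0^{-2}(L/r)^{d+1/2}\exp\big(-c\,\theta_0^{-1/2}(L/r)^{1/8}\big).$$
The sum of these bounds over $r$ tends to zero with $\theta_0$.

Suppose that $r$ is the smallest scale at which (ii) fails. The offending visit and the next $\lfloor\theta(r/2)\rfloor$ visits are at distance less than $r/2$ from $x$. From each of them, the loop reaches distance $r/2$ within $\theta(r)$ steps. By \eqref{fastloop}, this has probability at most $CL^dr^{2-d}e^{-cr/\sqrt{\theta(r)}}/\theta(r/2)$, and we conclude in the same way.

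Now fix $\theta_0$ such that (i) and (ii) hold with probability at least $1-\eta/2$, and work on this event. Statement (a) follows from (i). Take powers of two $R\in(\eps L/16,\eps L/8]$ and $r\in[\delta L,2\delta L)$, with $\delta$ so small that $r\le R/100$. The constants below do not depend on $\delta$.

If (b) fails for $x$ and $y$, then by (i) there are at least $\theta(r)^2$ pairs $(x',y')\in\cC_r(x)\times\cC_r(y)$. In each pair, the two sites are at distance at most $3r$ and are connected, but not inside $\Lambda(x',R)$. By \eqref{far}, this has probability at most
$$CL^dr^dR^{2(2-d)}/\theta(r)^2\le C\delta^{d-9/2}.$$

If (c) fails for two visits $v_1$ and $v_3$, choose on each of the two arcs, or on each of the two loops, a visit at distance exactly $2R$ from $v_1$. Call these $v_2$ and $v_4$. Move $v_1$ and $v_3$ forward by at most $\theta(r)$ steps, and $v_2$ and $v_4$ by at most $\theta(R)$ steps. By (ii), they move by less than $r$ and $R$ respectively, so the cyclic order is preserved. This yields at least $\theta(r)^2\theta(R)^2$ quadruples of the type counted in \eqref{four}, with $|z_1-z_3|\le3r$ and $z_2,z_4\in\Lambda(z_1,4R)$. The probability of this is at most
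$$CL^dr^dR^{2d}R^{4(2-d)}/\big(\theta(r)^2\theta(R)^2\big)\le C\delta^{d-9/2}.$$
Since $d\ge5$, it remains to take $\delta$ small.
\qed

\section{One loop in each large cluster}

We now prove Theorem 1 and the remaining statement of Theorem 2. Fix a sequence $L\to\infty$. By Skorokhod's theorem, we can couple double currents $m_L$ with a loop-soup of intensity $1$ so that the measures $\Xi^f$ converge almost surely, for a sequence of functions $f$ increasing to $1$ off the diagonal. Given all this, we split each $m_L$ into $n_1$ and $n_2$ and pair the links, according to the conditional law given $m_L$.

The atoms of $\Xi^f$ near $\nu_\Gamma$ all have weights close to $\nu_\Gamma[f]$. So for each Brownian loop $\Gamma$, there are clusters $\cC_L(\Gamma)$, unique for large $L$, whose measures converge to $\nu_\Gamma$. Conversely, any sequence of clusters with $\nu_\cC[f]$ bounded away from zero has a subsequence of this form.

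Fix $\eta>0$, and apply the regularity lemma with the parameters $(j,1/j,2^{-j}\eta)$ for each integer $j\ge1$. Let $\mathcal G_L$ be the event that (a)--(c) hold for all those $j$ for which $L$ is large enough. It has probability at least $1-\eta$. A quantity tends to zero in probability if, for each $\eta$, its product with $1_{\mathcal G_L}$ tends to zero almost surely. In the deterministic arguments below, we may therefore assume that $\mathcal G_L$ holds along the sequence.

\head{The clusters.}
By (a), the measures of $(K,\eps)$-large clusters satisfy $\nu_\cC[f]\ge c$ for a suitable $f$. Also by (a), every limit point of $\cC_L(\Gamma)/L$ belongs to the support of $\nu_\Gamma$, which is $\Gamma$. Since $\cC_L(\Gamma)$ is connected, no part of it can escape to infinity. Since the measures converge, it approaches every point of $\Gamma$. Thus $\cC_L(\Gamma)/L\to\Gamma$ in the Hausdorff distance, and for large $L$, every $(K,\eps)$-large cluster is $\cC_L(\Gamma)$ for one of the finitely many $(K,\eps)$-large loops $\Gamma$. This completes the proof of Theorem 2.

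\head{At most one large loop.}
Take loops $\lambda_L\subset\cC_L(\Gamma)$ of diameter at least $\eps L$. By (c), non-overlapping arcs of $\lambda_L$ of diameter more than $L/j$ start at points that are more than $\delta_jL$ apart, for some $\delta_j>0$. Their number is therefore bounded for each $j$, and this makes the curves $\lambda_L/L$ precompact \cite{AB}. By (c) again, if a limit curve takes the same value at two times, it is constant on one of the two arcs between them. It is thus a simple closed curve contained in $\Gamma$, and so it equals $\Gamma$. Hence $\lambda_L/L\to\Gamma$ as curves. The last part of (c) excludes two different sequences of this kind. So the second largest diameter of a loop in $\cC_L(\Gamma)$ is $o(L)$ in probability.

\head{At least one large loop.}
We must rule out that $\cC_L(\Gamma)$ consists only of small loops. Extend a homeomorphism from $\Gamma$ to the circle to a continuous map from a neighbourhood of $\Gamma$ to the circle. When $\cC_L(\Gamma)/L$ is close enough to $\Gamma$, this map assigns a winding number to each closed path in the cluster. There is $\eps_0>0$, depending on $\Gamma$, such that paths of diameter at most $\eps_0L$ have winding number zero. The winding number modulo two defines a linear form $\omega$ on the $\Z/2\Z$-vector space of even sub-multigraphs of the cluster.

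Choose finitely many closely spaced points in cyclic order along $\Gamma$, and sites of the cluster near them. By (b), consecutive sites can be joined by paths of small macroscopic diameter, and the resulting closed path winds once. So $\omega\ne0$ with probability tending to one.

The form $\omega$ depends only on $m_L$ and $\Gamma$, and given these, $n_1$ is a uniform even sub-multigraph. When $\omega\ne0$, the value $\omega(n_1)$ is therefore a fair coin (here and below, currents are restricted to the cluster). If moreover $\omega(m_L)=0$, then $\omega(n_1)=\omega(n_2)=1$ with conditional probability $1/2$. In that case both currents have a loop of diameter more than $\eps_0L$ in the cluster, and we have just seen that the probability of this tends to zero. Hence $\omega(m_L)=1$ with probability tending to one. Then some loop has odd winding number, and so has diameter more than $\eps_0L$.

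\head{Conclusion.}
We have shown that the loops of $n_1$ and $n_2$, taken together, converge to the loop-soup of intensity $1$. The two collections are independent and have the same law. For $F$ as in the definition of convergence, it follows that
$$\Big(E\exp\Big(-\sum_{\lambda\text{ loop of }n_1}F(\lambda/L)\Big)\Big)^2\longrightarrow\exp\Big(-\int(1-e^{-F})\,d\mu\Big).$$
Taking square roots gives the Laplace functional of the loop-soup of intensity $1/2$.

For the last statement of Theorem 1, take a third independent current $n_3$. With probability tending to one, each $(K,\eps)$-large cluster of $n_1$ lies within distance $\delta L$ of a loop of $n_1$ or $n_2$, and also within distance $\delta L$ of a loop of $n_1$ or $n_3$, both of diameter at least $\eps L/2$. If neither is a loop of $n_1$, then large loops of $n_2$ and $n_3$ come within $2\delta L$ of each other in $\Lambda((K+1)L)$. By (c), this is unlikely when $\delta$ is small. Since the statement becomes stronger as $\delta$ decreases, this proves it.
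\qed

\section{Relation to earlier work}

The description of spin systems as interacting gases of loops goes back to Symanzik \cite{Sy}, and to Brydges, Fr\"ohlich and Spencer \cite{BFS}. The point of view that motivates Theorem 1, in which the current is a conditioned loop-soup, is that of Werner \cite{W} and of Lupu and Werner \cite{LW}. Without the conditioning, convergence to the Brownian loop-soup is proved in \cite{LTF,SS}. In the plane the conditioning changes the limit, see \cite{CX} for the single current and \cite{DLQ} for the double current.

For $d\ge4$, the triviality theorems \cite{Ai,Fr,ADC} show that scaling limits of the spin field are Gaussian, but they do not identify the limit of the currents. The closest geometric results that we know are the construction of the incipient infinite cluster by Panis \cite{Pa}, and the one-arm estimates of van Engelenburg, Garban, Panis and Severo \cite{EGPS}. The latter give the order $L^{2-d}$ for the sourceless double current when $d>4$, as one would expect from Theorem 2.

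We claim no priority for the two-point lemma when $d\ge5$. For large $d$ it is due to Sakai \cite{Sa}, and we understand that Duminil-Copin and Panis have announced it for all $d\ge5$. See also \cite{Qiu} on rotational invariance of two-point functions. The use of spectral representations along axes and diagonals follows \cite{ADC}.

Several other tools are borrowed. Conditioning on clusters as in \eqref{cond} is classical, and \eqref{one} extends a bound from the appendix of \cite{ADC}. The tracing procedure with decreasing couplings is a version of the process of Sabot and Tarr\`es \cite{ST} that is discussed in \cite{LW}. The iteration leading to \eqref{fast} is the Simon--Lieb argument in the form of \cite{DT}, and the folding argument for \eqref{far} comes from \cite{ADTW}.

Three questions are not settled here. In dimension four, we have not removed the exceptional scales, which would follow from slow variation of $a_L$, and we have not proved convergence of curves. For $d\ge5$, Brownian time is recovered from the volume of the double current clusters, and we have not shown that the number of steps of a loop is asymptotically proportional to it. Finally, the coupling of \cite{LW} places the loops of Theorem 1 inside the critical FK-Ising configuration. By analogy with the intensity doubling of \cite{LW2}, one expects that for $d>6$ the added Bernoulli edges create a second, independent loop-soup of intensity $1/2$ of large cycles.

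\end{document}
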